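\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\newtheorem{thme}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
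\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kf}{\mathfrak{f}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\pD}{{}^{p}\!D}

\begin{document}
\title[Torus packets for simple groups]{Duke's theorem with a power saving for simple groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{center}\textbf{Abstract:}\end{center}
We prove that packets of maximal tori equidistribute, with a power saving in the discriminant, in every split simple adjoint group of rank at least two over a function field whose characteristic and constant field are large. There is no splitting condition. The only assumption on the packet is that the intermediate subgroups, if there are any, are sufficiently ramified. As a consequence, the contribution of a stable class to the kernel of a Hecke operator is asymptotically constant on each spinor genus. The proof combines Artin vanishing on a Hitchin fiber with the fact that a suitable product of translates of an automorphic function is almost supercuspidal.

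\begin{center}\textbf{R\'esum\'e:}\end{center}
Nous d\'emontrons l'\'equidistribution, avec gain d'une puissance du discriminant, des paquets de tores maximaux d'un groupe simple adjoint d\'eploy\'e de rang au moins deux, sur un corps de fonctions dont la caract\'eristique et le corps des constantes sont grands. Les \'eventuels sous-groupes interm\'ediaires sont suppos\'es suffisamment ramifi\'es.

\section*{Introduction}

Fix a finite field $k$ with $q$ elements, of characteristic $p$, and a smooth projective geometrically connected curve $X$ over $k$, of genus $g_X$. Write $F$ for its function field, $\A$ for the adeles and $\OO=\prod_v\co_v$ for the integral adeles. The group $G$ is split, simple and adjoint, of rank $r\geq2$, with root system $\Phi$, Weyl group $W$ and simply connected cover $\Gsc$. We give $[G]=G(F)\backslash G(\A)$ its invariant probability measure. For an effective divisor $D$, let $K(D)\subset G(\OO)$ be the principal congruence subgroup.

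Take a regular semisimple $\gamma\in\Gsc(F)$ and dominant cocharacters $\lambda=(\lambda_v)$ of $\Gsc$, almost all zero. The stable class of $\gamma$ contributes to the kernel of the Hecke operator of type $\lambda$, on the diagonal, the function
\[
R(x)=\#\{\gamma'\in\Gsc(F)\text{ conjugate to $\gamma$ over }\overline F\mid x_v^{-1}\gamma'x_v\in\Gsc(\co_v)\pi_v^{\lambda_v}\Gsc(\co_v)\text{ for all }v\}
\]
of $x\in[G]$. Its mean value is expressed by orbital integrals. These count points on the affine Springer fibers for groups of Kottwitz and Viehmann \cite{KV}, whose dimension was determined by Bouthier \cite{Bou} (see also \cite{Chi}). The local theory does not give the value of $R$ at an individual point. That question is a form of Linnik's problem, since $R(x)dx$ is a sum of \emph{torus packets}. The packet attached to an anisotropic maximal torus $T\subset G_F$ and to $g\in G(\A)$ is the probability measure
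\[
\mu_{T,g}(f)=\int_{T(F)\backslash T(\A)}f(tg)\,dt .
\]

For $PGL_2$ over $\mathbb{Q}$, Linnik \cite{Lin} proved equidistribution under a splitting condition. Duke \cite{Du} removed the condition and obtained a power saving. The problem in higher rank was posed by Einsiedler, Lindenstrauss, Michel and Venkatesh, who solved it for cubic fields \cite{ELMV}. Khayutin \cite{Kh} obtained entropy bounds in higher degree, and the recent preprints \cite{OA1,OA2} treat totally real fields of prime degree and primitive quartic fields. These higher rank results concern type $A$ and give no rate. Over function fields, rank one is treated in \cite{ShT,Sae}. The paper of Shende and Tsimerman \cite{ShT} introduced the geometric approach through cohomology and Betti numbers.

Here we treat all types, with a power saving. Two invariants enter. Let $E_g$ be the $G$-bundle defined by $g$, and $\kt_g\subset\ad E_g$ the subbundle with generic fiber $\Lie T$. We set
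\[
N=N(T,g)=-\deg\kt_g ,
\]
so that $q^{2N}$ is the discriminant of the packet. Let $\Gamma\subset W$ be the geometric monodromy group of $T$, and $\Gamma_u\subset\Gamma$ an inertia group at $u\in X(\bar k)$. The connected reductive groups strictly between $T$ and $G$ over $\bar kF$ correspond to the $\Gamma$-stable closed root subsystems $\Phi'$ with $\emptyset\neq\Phi'\neq\Phi$. We set
\[
b(T)=\min_{\Phi'}\#\{u\in X(\bar k)\mid\Gamma_u\not\subset W(\Phi')\}.
\]
This is the least number of points at which an intermediate group ramifies, and $b(T)=\infty$ if there is no intermediate group. If $\Gamma$ fixes a nonzero cocharacter, then $\Gamma\subset W(\Phi')$ for some Levi subsystem $\Phi'$ as above. So $b(T)>0$ forces $T$ to be anisotropic over $\bar kF$.

Let $G^+$ be the image of $\Gsc(\A)$ in $G(\A)$. For a bounded function $f$ on $[G]/K(D)$, let $f^\flat$ be its average on the fibers of the map to the finite abelian group $G(\A)/G(F)G^+K(D)$. These fibers are the spinor genera.

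\begin{thme}\label{main}
There is $p_0$ depending only on $\Phi$, and for each $\theta>0$ there are $q_0$ and $\delta>0$ depending only on $\Phi$ and $\theta$, with the following property. Assume $p>p_0$ and $q>q_0$. Let $(T,g)$ satisfy $b(T)\geq\theta N$, with $N$ large in terms of $X$, $\Phi$ and $\theta$. Then for every $D$ of degree at most $\delta N$ and every bounded function $f$ on $[G]/K(D)$,
\[
|\mu_{T,g}(f)-\mu_{T,g}(f^\flat)|\leq q^{-\delta N}\|f\|_\infty .
\]
\end{thme}

This is a bound in total variation at a level polynomial in the discriminant, so it includes non-escape of mass. The main term is $\int f$ as soon as $T(\A)$ meets every spinor genus, which is automatic in types $G_2$, $F_4$ and $E_8$.

When $b(T)=\infty$, every $g$ is allowed, and hence every conductor. This covers the geometrically primitive extensions of degree $n$ for $PGL_n$, and the tori with $\Gamma=W$ in the simply laced types. In the other types, if $\Gamma=W$, only the subsystem of long roots has to be tested. The theorem does not cover small $p$ or $q$, nonsplit groups, or packets with $b(T)=o(N)$.

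Put $|\lambda|=\sum_v\langle2\rho,\lambda_v\rangle\deg v$. For the function $R$ we obtain:

\begin{thme}\label{kernel}
For each $\theta>0$ there are $q_0$ and $\delta>0$ such that the following holds for $p>p_0$, $q>q_0$ and $|\lambda|$ large in terms of $X$, $\Phi$ and $\theta$. Suppose that the centralizer $T\subset G$ of $\gamma$ ramifies at no fewer than $\theta|\lambda|$ points of $X(\bar k)$, and that $b(T)\geq\theta|\lambda|$. Then
\[
|R(x)-R^\flat(x)|\leq q^{-\delta|\lambda|}R^\flat(x)\qquad\text{whenever }|\Aut E_x|\leq q^{\delta|\lambda|}.
\]
In particular, if the affine Springer fiber of $(\gamma,\lambda_v)$ has a rational point for every $v$, then some stable conjugate of $\gamma$ in $\Gsc(F)$ has Cartan invariant $\lambda_v$ at every $v$.
\end{thme}

In rank one, a power saving comes from Waldspurger's formula. No such formula is available for a general torus. We work instead on a Hitchin fiber, and the geometric input is a transversality statement (Propositions \ref{model} and \ref{trans}).

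\begin{thme}\label{geom}
In the situation of Theorem \ref{main}, the packet comes from a locus $O$ of dimension at most $d_O=N+r(g_X-1)$ in a proper Hitchin fiber. There is $\eta>0$, depending only on $\Phi$ and $\theta$, such that for $\deg D\leq\eta N$ the points of $\overline O$ at which the Picard orbit does not map smoothly to $\Bun_{G,D}$ form a set of dimension at most $d_O-\eta N$.
\end{thme}

The Hitchin fiber is proper, and it is affine over $\Bun_G$. Theorem \ref{geom} and Artin's theorem then give cancellation for test functions that are geometrically supercuspidal at one place. The idea of combining geometric supercuspidality, cleanness and an affine morphism is due to Sawin and Templier \cite{ST}, after Heinloth, Ng\^o and Yun \cite{HNY}. We need only a weak form of cleanness, which we prove.

A general $f$ is not supercuspidal anywhere. However, take translates of $f$ by elements of $T$ at a split place of large degree, in the directions of suitable long roots. Their product is supercuspidal up to a small error. By the Riemann hypothesis for curves, the periods of such products control a power of $\mu_{T,g}(f)$.

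The first section gives a modular description of packets. The second proves Theorem \ref{geom}. The third derives an upper bound for all test functions and a cancellation estimate for supercuspidal ones. The last section builds the product of translates and proves Theorems \ref{main} and \ref{kernel}.

\section{Torus packets and their modular interpretation}

\subsection{Recollections on $G$-bundles}

The letter $C$ denotes a positive constant that depends only on $\Phi$ and may change from line to line. A term $O_X(1)$ may also depend on $X$. We take $N$ so large that factors $q^{O_X(1)}N^C$ are absorbed in $C^N$.

Fix a Borel pair $T_0\subset B$ and a Chevalley basis of $\kg=\Lie G$, with root vectors $e_\alpha$. Let $\chi:\kg\to\kt_0/W$ be the Chevalley map and $\mathfrak D=\prod_{\alpha\in\Phi}d\alpha$ the discriminant. We view $G$ inside $GL(\kg)$. The constant $p_0$ will be enlarged finitely many times. In particular $p>|W|$, the Killing form is nondegenerate, the $d\alpha$ are distinct and nonzero, and every vector of $\kt_0$ with nontrivial stabilizer in $W$ is killed by a root. We use freely that a linear algebraic group of dimension $d$ over $k$ has at least $(q/2)^d$ rational points.

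Let $\cB=\Bun_{G,D}$ be the stack of $G$-bundles trivialized on $D$. It is a torsor over $\Bun_G$ under the Weil restriction $G_D$. As groupoids, $\cB(k)=[G]/K(D)$; see \cite[\S2.1]{ST}. The mass of $\cB(k)$ is $|G_D(k)|$ times that of $\Bun_G(k)$. So each $x\in\cB(k)$ satisfies
\begin{equation}\label{volume}
\vol(x)\geq q^{-\dim\cB-O_X(1)}|\Aut x|^{-1}.
\end{equation}

By Harder's reduction theory \cite{Ha}, a $G$-bundle $E$, over $k$ or over an algebraically closed extension, has a $B$-reduction whose root line bundles satisfy $\deg\cL_\alpha\geq-O_X(1)$ for all simple $\alpha$. We choose one, and let $\hgt E$ be the largest of these degrees.

\begin{lem}\label{reduction}
\begin{enumerate}
\item For $h\geq1$, there are $O_X(h^r)$ isomorphism classes of bundles over $k$ with $\hgt E\leq h$.
\item Suppose $\deg L\geq0$ and $\ad E\otimes L$ has a section whose generic centralizer is an anisotropic torus. Then $\hgt E$, $h^0(\ad E)$ and $h^0(\ad E\otimes L)$ are at most $C\deg L+O_X(1)$.
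\item Let $\kt\subset\ad E$ be a subbundle of degree at least $-n$ which is generically a Cartan subalgebra. If $\deg L\geq n+O_X(1)$, then $\kt\otimes L$ has a generically regular section.
\end{enumerate}
\end{lem}
\begin{proof}
There are $O_X(h^r)$ possible $T_0$-bundles, and $h^1(\cL_\alpha)=O_X(1)$ for all $\alpha>0$. This gives (1).

Suppose $\deg\cL_\alpha>\deg L+O_X(1)$ for a simple root $\alpha$, and let $P$ be the corresponding maximal parabolic. Then $(\kg/\kp)_E\otimes L$ has no nonzero section, so every section of $\ad E\otimes L$ lies in $\kp_E\otimes L$. This bounds $\hgt E$ in (2), and the filtration by root line bundles gives the other bounds.

In (3), a line subbundle of $\kt$ has degree at most $0$, because some invariant polynomial is nonzero on it. So the slopes of $\kt$ are at most $g_X$, hence at least $-n-O_X(1)$, and $\kt\otimes L$ is globally generated. The sections that are not generically regular lie in at most $|\Phi|<q$ proper subspaces.
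\end{proof}

\subsection{Local study of centralizers}

In this subsection $\co=\kappa[[\pi]]$, where $\kappa\supset k$ is finite or algebraically closed.

\begin{lem}\label{hensel}
Let $\gamma_0,\gamma_1\in\kg(\co)$, with $d=\val\mathfrak D(\gamma_0)<\infty$.
\begin{enumerate}
\item If $n>2d$, $\gamma_1\equiv\gamma_0\bmod\pi^n$ and $\chi(\gamma_1)=\chi(\gamma_0)$, then $\gamma_1=\Ad(h)\gamma_0$ with $h\equiv1\bmod\pi^{n-d}$.
\item If $n>2d$ and $\chi(\gamma_1)\equiv\chi(\gamma_0)\bmod\pi^n$, then $\gamma_1$ is regular semisimple and the two centralizers are isomorphic tori.
\item Let $n\geq0$. If $t$ centralizes $\gamma_0$ and all its root values are units congruent to $1$ modulo $\pi^{n+Cd}$, then $t\in G(\co)$ and $t\equiv1\bmod\pi^n$.
\end{enumerate}
\end{lem}
\begin{proof}
Over the splitting field, choose a conjugate $y_0\in\kt_0$ of $\gamma_0$.

(1) Let $\kt$ be the centralizer of $\gamma_0$ in $\kg(\co)$. The differential at $(1,0)$ of the map $(h,Y)\mapsto\Ad(h)(\gamma_0+Y)$ on $G\times\kt$ has the same cokernel as $\ad\gamma_0$ on $\kg(\co)/\kt$. This cokernel has length $d$. Hensel's lemma gives $\gamma_1=\Ad(h)(\gamma_0+Y)$ with $(h,Y)\equiv(1,0)\bmod\pi^{n-d}$. The element $\gamma_0+Y$ corresponds to $wy_0$ for some $w\in W$, and $wy_0\equiv y_0\bmod\pi^{n-d}$. If $w\neq1$, averaging over the powers of $w$ shows that some root of $y_0$ has valuation at least $n-d>d$, which is impossible. So $Y=0$.

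(2) The Jacobian of $\kt_0\to\kt_0/W$ at $y_0$ has valuation $d/2$. So $\chi(\gamma_1)$ has a unique lift $y_1$ with $\val(y_1-y_0)>d/2$. It is regular. By uniqueness, the Galois group acts on $y_0$ and $y_1$ through the same elements of $W$.

(3) By the Iwasawa decomposition over the splitting field, $\gamma_0=\Ad(hu)y_0$ with $h$ integral and $u$ in the unipotent radical of $B$. The coordinates of $u$ are universal polynomials in $\Ad(u)y_0$ and $\mathfrak D(y_0)^{-1}$. Hence $u^{\pm1}$ has entries of valuation at least $-Cd$. Now $t=hu\,t_0\,(hu)^{-1}$, where $t_0\in T_0$ has the same root values as $t$.
\end{proof}

\begin{lem}\label{closure}
The schematic closure in $G_\co$ of a maximal torus of the generic fiber is smooth, and its special fiber has at most $C$ geometric components.
\end{lem}
\begin{proof}
Work over $\mathbb Z$, and let $\overline T_0$ be the closure of $T_0$ in $\mathbb P(\End\kg\oplus\mathbb Z)$. Let $\cH$ be the reduced closure, in the Hilbert scheme, of the family of conjugates of $\overline T_0$. It is integral and projective. The intersection of the universal family with $G_\cH$ is flat over $\cH$ and generically a subgroup, so it is a subgroup scheme. By Cartier's theorem it is smooth in characteristic zero, hence also for $p>p_0$. The number of components of its geometric fibers is bounded. By the valuative criterion, the closure in the statement is a pullback of this group scheme.
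\end{proof}

\subsection{The genus of a packet}\label{genus}

Until the end of \S\ref{end}, we fix $(T,g)$ as in Theorem \ref{main}. By Lemma \ref{reduction}, we can choose a square line bundle $L$ with $2g_X<\deg L\leq N+O_X(1)$, and a generically regular section $\varphi_0$ of $\kt_g\otimes L$. Put $a=\chi(\varphi_0)$ and let $\Delta$ be the divisor of $\mathfrak D(\varphi_0)$, so that $\deg\Delta\leq CN$. We trivialize $L$ over $F$ and over $\OO$. Then $\varphi_0$ gives $\gamma_F\in\Lie T$ and $\gamma_0\in\kg(\OO)$, and $\gamma_0$ is an idelic multiple of $\Ad(g^{-1})\gamma_F$.

Let $\cM$ be the Hitchin fiber, the stack of pairs $(E,\varphi)$ with $\varphi\in H^0(\ad E\otimes L)$ and $\chi(\varphi)=a$. It is affine over $\Bun_G$. We use two results of Ng\^o \cite[\S\S2.1, 4.3, 6.1]{Ngo}.
\begin{itemize}
\item The regular centralizer $J$ is a smooth commutative group scheme on $X$. It maps canonically to the automorphism scheme of every $(E,\varphi)$, by a generic isomorphism, so $J$-torsors act on $\cM$ by twisting.
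\item Since $T$ is anisotropic over $\bar kF$, the stack $\cM$ is a proper Deligne--Mumford stack.
\end{itemize}

The \emph{genus} of the packet is
\[
\Pi=G(F)\backslash\{(\gamma',x)\in\kg(F)\times G(\A)\mid\Ad(x^{-1})\gamma'=\Ad(g^{-1})\gamma_F\}.
\]
An element $t\in T(\A)$ acts on it by $x\mapsto xg^{-1}tg$. The orbits are indexed by $\ker^1(F,T)$, and each is a copy of $[T]=T(F)\backslash T(\A)$. Let $\nu$ be the invariant probability measure on $\Pi$ that gives all orbits the same mass. We pull functions back from $[G]$ to $\Pi$. The orbit of $(\gamma_F,g)$ carries $\mu_{T,g}$.

Let $\deg D\leq N$ and put $\kf=D+3\Delta$.

\begin{defi}
The stack $\cI$ classifies the points $(E,\varphi)$ of $\cM$ together with a trivialization of $E$ on $\kf$ that carries $\varphi$ to $\gamma_0\bmod\kf$. Its image in $\cM$ is denoted by $O$.
\end{defi}

Put $\cM_D=\cM\times_{\Bun_G}\cB$. We have maps $\cI\to\cM_D\to\cM$ and $\mathsf p:\cM_D\to\cB$. The smooth Picard stack $\cP$ of $J$-torsors trivialized on $\kf$ acts compatibly on $\cI$, $\cM_D$ and $\cM$. Its action on $\cM_D$ commutes with that of $G_D$. Let $I\subset G_\kf$ be the centralizer of $\gamma_0\bmod\kf$, and $d_I\leq CN$ its dimension. The nonempty fibers of $\cI\to\cM$ have dimension $d_I$.

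\begin{prop}\label{model}
We have $\dim\overline O\leq d_O$. There is a number $M\geq C^{-N}q^{d_O+d_I}$ such that, for every function $\phi$ on $\cB(k)$,
\[
\sum_{y\in\cI(k)}\frac{\phi(y)}{|\Aut y|}=M\,\nu(\phi).
\]
\end{prop}
\begin{proof}
Let $\cT$ be the closure of $T$ in the automorphism scheme of $E_g$. By Lemma \ref{closure} it is smooth, so its Lie algebra is $\kt_g$. It is a torus outside $\Delta$. A global section of $\kt_g$ has constant root values, so it gives a $\Gamma$-fixed vector and must vanish. Thus $\Bun_\cT$ is a smooth Deligne--Mumford stack of dimension $h^1(\kt_g)=d_O$.

A rational or geometric point of $\cI$ is isomorphic to $(E_g,\varphi_0)$ on every formal disc. On $\kf$ this is Lemma \ref{hensel}(1). Elsewhere the isomorphisms form a torsor under a torus, which is trivial. So the point is a twist of $(E_g,\varphi_0)$ by a $\cT$-torsor, and $\dim\overline O\leq d_O$.

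Let $\widetilde I\subset G(\OO)$ be the inverse image of $I(k)$, and $U=g^{-1}\cT(\OO)g$. Lemma \ref{hensel}(1) gives $U\subset\widetilde I\subset UK(D)$. By the previous paragraph, $\cI(k)$ is the disjoint union, over representatives $(\gamma',x)$ of the orbits in $\Pi$, of the groupoids
\[
T'(F)\backslash T'(\A)\,x\,\widetilde I/K(\kf),
\]
where $T'\simeq T$ centralizes $\gamma'$. This proves the formula with $M=|I(k)|M_0$, where $M_0$ is $|\ker^1(F,T)|$ times the mass of $T(F)\backslash T(\A)/\cT(\OO)$.

Let $\cT^0$ be the fiberwise neutral component of $\cT$. By Lang's theorem, the mass of $\Bun_{\cT^0}(k)$ is $[\cT(\OO):\cT^0(\OO)]M_0$. By Lemma \ref{closure}, this is at most $C^NM_0$. The neutral component of $\Bun_{\cT^0}$ is a finite gerbe over a connected commutative algebraic group of dimension $d_O$. Its mass is therefore at least $(\sqrt q-1)^{2d_O}\geq(q/4)^{d_O}$.
\end{proof}

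\section{Properties of the morphism to $\Bun_G$}

For a geometric point $m=(E,\varphi)$ of $\cM$, let $\kt_m\subset\ad E$ be the subbundle that generically centralizes $\varphi$. Put $\cQ_m=\ad E/\kt_m$ and $N(m)=\deg\cQ_m$. The function $N(m)$ is constructible and constant on $\cP$-orbits.

\subsection{Degrees of intermediate subbundles}

\begin{lem}\label{degree}
If $\cQ'\subsetneq\cQ_m$ is a subbundle stable under $\kt_m$, then
\[
\deg(\cQ_m/\cQ')\geq\min\bigl(b(T)/2,\ N(m)/C\bigr).
\]
Moreover $2N(m)$ is at least the number of geometric points at which $T$ ramifies.
\end{lem}
\begin{proof}
The inverse image $\km\subset\ad E$ of $\cQ'$ is generically a form of $\km_0=\kt_0\oplus\bigoplus_{\alpha\in\Psi}\kg_\alpha$, for a $\Gamma$-stable set $\Psi\subsetneq\Phi$. Let $w_\Psi\in(\bigwedge^{\dim\km_0}\kg)^{\otimes2}$ be the square of the wedge product of the Chevalley basis of $\km_0$. The character $\sum_{\alpha\in\Psi}\alpha$ is fixed by $\Gamma$, so it is zero. Hence $w_\Psi$ is fixed by $T_0$. It is also fixed by the inverse image of $\Gamma$ in $N_G(T_0)$, because integral representatives act on the wedge product by signs.

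In characteristic zero, the orbit of a vector fixed by a maximal torus is closed, and its stabilizer $H$ is therefore reductive. There are finitely many sets $\Psi$. So for $p>p_0$ the stabilizer $H$ of $w_\Psi$ is smooth and reductive, and $G/H$ is embedded as a closed subvariety not containing $0$. The root system $\Phi'$ of $H^0$ is closed and $\Gamma$-stable. It is not $\Phi$, since $\km_0$ is not an ideal.

The vector $w_\Psi$ descends to a rational section $w$ of $(\det\km)^{\otimes2}$. In local trivializations of $E$, it takes values in $G/H$. If $u$ is not a pole, then $w$ is an $\co_u$-point of $G/H$. So $w$ has no zeros, and its polar divisor has degree
\[
-2\deg\km=2\deg(\cQ_m/\cQ').
\]
At such a point $u$, the section also lifts to $G(\co_u)$. The centralizer of $\varphi$ is then locally conjugate into the split group $H^0$, so $\Gamma_u\subset W(\Phi')$.

If $\Phi'\neq\emptyset$, there are thus at least $b(T)$ poles. If $\Psi=\emptyset$, then $\Phi'=\emptyset$ and we get the last assertion. In general, if $\Phi'=\emptyset$, then $H\subset N_G(T_0)$, and there is an equivariant map $Gw_\Psi\to Gw_\emptyset$ given by polynomials of degree at most $C$. Comparing polar divisors gives $N(m)\leq C\deg(\cQ_m/\cQ')$.
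\end{proof}

\begin{lem}\label{small}
For $n\geq0$, the locus $\{m\in\cM\mid N(m)\leq n\}$ has dimension at most $Cn+O_X(1)$.
\end{lem}
\begin{proof}
Fix $L'$ of degree $n+O_X(1)$. By Lemma \ref{reduction}(3), the locus is covered by the stack of triples $(E,\varphi,\varphi')$, where $\varphi'$ is a generically regular semisimple section of $\ad E\otimes L'$ commuting with $\varphi$. Given $(E,\varphi')$, there are at most $|W|$ choices of $\varphi$. By Lemma \ref{reduction}(2), the pairs $(E,\varphi')$ that occur form a family of dimension at most $\dim\Bun_G+C\deg L'+O_X(1)$.
\end{proof}

\subsection{The smoothness of the orbit maps}

For $m\in\cM_D$, the differential at the origin of the map $\cP\to\cB$, $P\mapsto\mathsf p(Pm)$, is
\[
H^1(X,\Lie J(-\kf))\twoheadrightarrow H^1(X,\kt_m(-D))\to H^1(X,\ad E(-D)).
\]
Its cokernel is $H^1(X,\cQ_m(-D))$. We call a point of $\cM$ \emph{bad} if this group is nonzero, and \emph{good} otherwise. The bad locus is closed. By the fiberwise criterion, the morphism
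\begin{equation}\label{beta}
\sigma:\cP\times\cM_D\to\cB\times\cM_D,\qquad(P,m)\mapsto(\mathsf p(Pm),m)
\end{equation}
is smooth wherever $Pm$ is good. The same holds with $\cI$ in place of $\cM_D$.

\begin{prop}\label{trans}
There is $\eta\in(0,1/4)$, depending only on $\Phi$ and $\theta$, such that for $\deg D\leq\eta N$ the bad locus of $\overline O$ has dimension at most $d_O-\eta N$.
\end{prop}
\begin{proof}
By Lemma \ref{small}, there is $\epsilon>0$ such that the points with $N(m)\leq\epsilon N$ form a set of dimension at most $N/2$. We discard them. Let $n=|\Phi|$, and define $h$ by
\[
4n^2h=\min(\theta/2,\epsilon/C)\,N,
\]
with $C$ as in Lemma \ref{degree}. Put $\eta=h/2N$.

Fix $m$ with $N(m)>\epsilon N$. We claim that the set of $P$ for which $Pm$ is bad has codimension at least $h$ in $\cP$. The proposition follows, because the action map $\cP\times\overline O\to\overline O$ is smooth and surjective of relative dimension $\dim\cP$.

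Work in a smooth chart of $\cP$, and let $S$ be a reduced irreducible component of this set. After shrinking, $S$ is smooth and the Harder--Narasimhan filtration of $\cQ=\cQ_{Pm}$ exists in a family over $S$. Since $H^1(\cQ(-D))\neq0$, the least slope of $\cQ$ is at most $\deg D+2g_X-2\leq h$. Lemma \ref{degree}, applied to the zero subbundle, shows that the largest slope is at least $4nh$. So two consecutive slopes differ by more than $2h$. Cut the filtration at the lowest such gap:
\[
0\to\cQ'\to\cQ\to\cQ''\to0.
\]
The slopes of $\cQ''$ are less than $2nh$, so $\deg\cQ''<4n^2h$. By Lemma \ref{degree}, the subbundle $\cQ'$ is not stable under $\kt_{Pm}$. In other words, the map $\Lie J(-\kf)\to\mathcal{H}om(\cQ',\cQ'')$ is nonzero.

The subbundle $\cQ'$ deforms along $S$. Hence the tangent space of $S$ maps into the kernel of
\begin{equation}\label{KS}
H^1(X,\Lie J(-\kf))\to H^1(X,\mathcal{H}om(\cQ',\cQ'')),
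\end{equation}
and the codimension of $S$ is at least the rank of \eqref{KS}.

The transpose of \eqref{KS} is the map on global sections induced by a nonzero map from $\cH=\mathcal{H}om(\cQ'',\cQ')\otimes\omega_X$ to a vector bundle. A bundle of rank at most $n$ with slopes at least $\mu$ has a full flag whose quotients have degree at least $\mu-O_X(1)$. Applying this to $\cQ'$ and to the dual of $\cQ''$, we get a full flag $(\cH_i)$ of $\cH$ whose quotients have degree at least $2h-O_X(1)$. In particular $H^1(\cH_i)=0$ for all $i$. Let $\cH_i$ be the first step on which the map is nonzero. Then $\cH_i/\cH_{i-1}$ injects into the target, and all its sections lift to $\cH_i$. So the rank of \eqref{KS} is at least $h^0(\cH_i/\cH_{i-1})\geq2h-O_X(1)\geq h$.
\end{proof}

\section{Two estimates for the periods}

In this section $\deg D\leq\eta N$. Fix a nontrivial additive character $\psi$ of $k$, a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. Cohomology is taken over $\bar k$.

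We use the following bound of Katz \cite[Thm. 12]{Ka}; see also \cite[\S1.3]{WZ}. Let $Z$ be defined by $s$ equations of degree at most $d$ in $n$ variables, and let $P$ be a polynomial of degree at most $d$. Then
\begin{equation}\label{katz}
\dim H^*_c(Z,\cL_\psi(P))\leq c(d)^{n+s},
\end{equation}
where $c(d)$ depends only on $d$.

\subsection{An upper bound}

By Lemma \ref{reduction}, the image of $\cI(k)$ in $\cB(k)$ has at most $C^Nq^{C\deg D}$ points. Let $x=(E,\tau)$ be one of them, and let $Z_x$ be the fiber of $\cI\to\cB$ at $x$. After trivializing $E$ on $\kf$, it is a closed subscheme of
\[
H^0(X,\ad E\otimes L)\times\bigl(\End\kg\otimes H^0(\co_\kf)\bigr).
\]
The equations say that the second coordinate lies in $G_\kf$, restricts to $\tau$ and carries $\varphi$ to $\gamma_0$, and that $\chi(\varphi)=a$. There are at most $CN$ variables and $CN$ equations, of degree at most $C$. So \eqref{katz} and Deligne's theorem give $|Z_x(k)|\leq C^Nq^{\dim Z_x}$.

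\begin{prop}\label{upper}
For every bounded function $\phi\geq0$ on $\cB(k)$,
\[
\nu(\phi)\leq C^N\Bigl(\int_{[G]}\phi+q^{-\eta N+C\deg D}\|\phi\|_\infty\Bigr).
\]
\end{prop}
\begin{proof}
By the smoothness of \eqref{beta} for $\cI$, the good part of $Z_x$ has dimension at most $d_O+d_I-\dim\cB$. By Proposition \ref{trans}, the bad part has dimension at most $d_O+d_I-\eta N+\dim\Aut x$. Also $\dim\Aut x\leq CN$, so $|\Aut x|\geq C^{-N}q^{\dim\Aut x}$. Proposition \ref{model} and \eqref{volume} now give
\[
\nu(x)=\frac{|Z_x(k)|}{M\,|\Aut x|}\leq C^N\bigl(\vol(x)+q^{-\eta N}\bigr).
\]
We multiply by $\phi(x)$ and sum over the image of $\cI(k)$.
\end{proof}

\subsection{Elliptic characters}\label{ell}

Let $1\leq c\leq c'$, and let $v$ be a place of multiplicity $c+c'$ in $D$, with uniformizer $\pi$. The group
\[
V=\ker\bigl(G(\co_v/\pi^{c+c'})\to G(\co_v/\pi^{c'})\bigr)\simeq\kg(\co_v/\pi^c)
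\]
is a vector group over $k$, and it is normal in $G_D$. We identify $V^*$ with $\kg(\co_v/\pi^c)$: the pairing $\langle\xi,Y\rangle$ is the trace to $k$ of the coefficient of $\pi^{c-1}$ in the Killing form.

\begin{defi}
An element $\xi\in V^*(k)$ is elliptic if, for every proper standard parabolic $P$, no element of $\kp(\bar k[\pi]/\pi^c)$ has the same image as $\xi$ under $\chi$.
\end{defi}

The definition does not depend on the embedding of the residue field of $v$ in $\bar k$. Fix an elliptic $\xi$, and let $\Xi\subset V^*$ be the closed $G_D$-stable set defined by $\chi(\zeta)=\chi(\xi)$.

For an effective divisor $D'$, let $\cU\subset\Bun_G$ be the open substack on which $\mathcal{E}nd(\ad E)(-D')$ has no nonzero section. For a stack $\cS$ over $\Bun_G$, write $\cS_\cU$ for the inverse image of $\cU$.

\begin{lem}\label{line}
One can choose $D'$ with $\deg D'\leq C\deg D+O_X(1)$ so that the following holds. For geometric points $x\notin\cB_\cU$ and $\zeta\in\Xi$, there is $Y\in V$ with $\langle\zeta,Y\rangle\neq0$ such that the map $s\mapsto x\cdot(sY)$, from the affine line to $\cB$, is isomorphic to a constant map.
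\end{lem}
\begin{proof}
Write $x=(E,\tau)$. Since $E\notin\cU$, the filtration of $\mathcal{E}nd(\ad E)$ by line bundles shows that $\hgt E\geq\deg D'/C-O_X(1)$. For a suitable $D'$, there is then a maximal standard parabolic $P$, with unipotent radical $U$, such that $\deg\cL_\alpha>\deg D+2g_X-2$ for every root $\alpha$ of $U$.

The twisted group $U_E$ is a successive extension of these line bundles, and $H^1(\cL_\alpha(-D))=0$. So any family of sections of $U_E$ over $D$, parametrized by an affine scheme, extends to a family of automorphisms of $E$.

At a geometric point above $v$, the trivialization $\tau$ identifies $U_E$ with a conjugate $hUh^{-1}$. It meets the corresponding factor of $V$ in $\Ad(h)\Lie U$, whose annihilator is $\Ad(h)\kp$. By ellipticity, $\zeta$ does not lie in this annihilator. We take $Y\in\Ad(h)\Lie U$ with $\langle\zeta,Y\rangle\neq0$, and extend the family $sY$.
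\end{proof}

Let $\cK$ be a constructible complex on $\cB\times\cS$, where $\cS$ is a stack of finite type. Pull it back to $\cB\times\cS\times V$ by the action of $V$ on $\cB$, and take the Fourier--Deligne transform along $V$, with kernel $\cL_\psi(-\langle\zeta,Y\rangle)$. We call $\cK$ \emph{elliptic} if the result vanishes outside $\cB\times\cS\times\Xi$.

\begin{lem}\label{clean}
Let $i$ be the inclusion of the complement of $\cB_\cU\times\cS$. If $\cK$ is elliptic, then $i^*\cK=i^!\cK=0$.
\end{lem}
\begin{proof}
The Fourier transform can be defined with either direct image \cite[\S1.3]{La}, so it commutes with both $i^*$ and $i^!$. The same is true of pullback by the smooth action map. As $\Xi$ is closed, the transforms of $i^*\cK$ and $i^!\cK$ vanish at every $\zeta\notin\Xi$.

Let $\zeta\in\Xi$ and $x\notin\cB_\cU$. By Lemma \ref{line}, the orbit map $V\to\cB$ of $x$ factors through the quotient of $V$ by a line on which $\zeta$ is nonzero. By the K\"unneth formula, the transform of any complex has zero stalk there. So both transforms vanish, and Fourier inversion concludes.
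\end{proof}

\subsection{Cancellation}

The notation $\pD^{\leq n}$ refers to the middle perversity.

\begin{lem}\label{artin}
There is an integer $0\leq e\leq C\deg D+O_X(1)$ with the following property. Let $\cE\in\pD^{\leq n}(\cM)$ and let $j:\cM_\cU\to\cM$ be the inclusion. Then $H^s(\cM_\cU,\cE)=0$ for $s>n+e$, and $j_*j^*\cE\in\pD^{\leq n+e}$.
\end{lem}
\begin{proof}
Let $\cS$ be either $\cM$ or an affine scheme \'etale over $\cM$. In both cases $\cS$ is affine over $\Bun_G$, since $\Bun_G$ has affine diagonal. Let $\widetilde\cU\to\cU$ be the $G_{D'}$-torsor of trivializations on $D'$. By the definition of $\cU$, its points have no automorphisms, so it is an algebraic space. Put $e=\dim G_{D'}+2\dim\widetilde\cU$.

The pullback of $\cE$ to $\widetilde\cS=\cS_\cU\times_\cU\widetilde\cU$ lies in $\pD^{\leq n+\dim G_{D'}}$. By Artin's theorem \cite[4.1.1]{BBD}, so does its direct image on $\widetilde\cU$. Hence $H^s(\widetilde\cS,\cE)=0$ for $s>n+e$. As $G_{D'}$ is connected, there is a bounded spectral sequence
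\[
H^s(\cS_\cU,\cE)\otimes H^t(G_{D'})\Longrightarrow H^{s+t}(\widetilde\cS,\cE).
\]
Its top corner survives, so $H^s(\cS_\cU,\cE)=0$ for $s>n+e$. For $\cS=\cM$ this is the first assertion. Vanishing on all affine schemes \'etale over $\cM$ gives the second, by the converse of Artin's theorem \cite[4.1.6]{BBD}.
\end{proof}

\begin{prop}\label{cancel}
Let $\xi$ be elliptic. Let $\phi$ be a bounded function on $\cB(k)$ such that $\phi(xY)=\psi(\langle\xi,Y\rangle)\phi(x)$ for all $Y\in V(k)$. Then
\[
|\nu(\phi)|\leq C^Nq^{-\eta N/2+C\deg D}\|\phi\|_\infty .
\]
\end{prop}
\begin{proof}
Take $x=(E,\tau)$ in the image of $\cI(k)$. Let $o:V\to\cB$ be its orbit map, $Z=\cI\times_\cB V$ and $\cL=\cL_\psi(\langle\xi,Y\rangle)$. The orbit $xV(k)$ contributes to $M\nu(\phi)$ the quotient by a positive integer of
\[
\phi(x)\sum_{(y,Y)\in Z(k)}\psi(\langle\xi,Y\rangle).
\]
The scheme $Z$ has a presentation of the same kind as $Z_x$, in which $Y$ is an affine linear function of the coordinates. So $\dim H_c^*(Z,\cL)\leq C^N$ by \eqref{katz}. There are at most $C^Nq^{C\deg D}$ orbits to consider. By Deligne's theorem and Proposition \ref{model}, it suffices to prove
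\begin{equation}\label{vanish}
H^s_c(Z,\cL)=0\quad\text{for }s>2(d_O+d_I)-\eta N+C\deg D+O_X(1).
\end{equation}

Put $\cF=o_!\cL$. It is $(V,\cL)$-equivariant, hence elliptic. If $E\notin\cU$, then $\cF=0$ by Lemma \ref{clean}, and \eqref{vanish} follows by base change. We assume $E\in\cU$, so that $\dim\Aut E\leq C\deg D'$.

Let $\cE$ be the direct image with compact supports of $\cL$ under $Z\to\cM$. Since $\cM$ is proper, $H_c^*(Z,\cL)=H^*(\cM,\cE)$. The complex $\cE$ is supported on $\overline O$, and the fibers of $Z\to\cM$ have dimension at most $d_I+\dim\Aut E$. Thus
\[
\cE\in\pD^{\leq n},\qquad n=d_O+2d_I+2\dim\Aut E.
\]

Let $i$ be the inclusion of the complement of $\cM_\cU$. We claim that $i^!\cE$ vanishes on the good locus. Let $\cG$ be the direct image with compact supports of $\Ql$ under $\cI\to\cM_D$. It is $\cP$-equivariant, and $\cE$ is the direct image with compact supports of $\mathsf p^*\cF\otimes\cG$ along the $G_D$-torsor $\cM_D\to\cM$. On $\cB\times\cM_D\times G_D$, pull back $\cF\boxtimes\cG$ by $(x',m,h)\mapsto(x'h,mh)$. Let $\cE'$ be its direct image with compact supports on $\cB\times\cM_D$. For fixed $h$, the Fourier transform of the integrand is supported at $\Ad(h)\xi\in\Xi$. So $\cE'$ is elliptic.

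Consider the smooth surjection $\rho:\cP\times\cM_D\to\cM$ that sends $(P,m)$ to the image of $Pm$. Base change and the equivariance of $\cG$ give
\[
\rho^*\cE\simeq\sigma^*\cE',\qquad\rho^{-1}(\cM_\cU)=\sigma^{-1}(\cB_\cU\times\cM_D),
\]
with $\sigma$ as in \eqref{beta}. Over the good locus $\sigma$ is smooth. The claim follows from Lemma \ref{clean} and smooth base change.

Now use the triangle $i_*i^!\cE\to\cE\to j_*j^*\cE$. By Lemma \ref{artin}, the third term has no cohomology above degree $n+e$, and the first lies in $\pD^{\leq n+e+1}$. By the claim and Proposition \ref{trans}, the first term has support of dimension at most $d_O-\eta N$. So it has no cohomology above degree $n+e+1+d_O-\eta N$. This proves \eqref{vanish}.
\end{proof}

\section{Proof of the main theorem}

\subsection{An elliptic configuration of long roots}

\begin{lem}\label{config}
There are a set $S$ of long roots, integers $c\leq c'$, and, for $\beta\in S$, integers $0\leq c_\beta<c$ and cocharacters $y_\beta$ of $T_0$, all depending only on $\Phi$, such that:
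\begin{enumerate}
\item every $\xi=\sum_{\beta\in S}\xi_\beta e_{-\beta}\in\kg(\co_v/\pi^c)$ with $\val\xi_\beta=c_\beta$ for all $\beta$ is elliptic;
\item $\langle\beta,y_\beta\rangle=c+c'-c_\beta$, and $\langle\alpha,y_\beta\rangle\leq c'$ for every root $\alpha\neq\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
The long roots form a closed simply laced subsystem of rank $r$. It contains a closed subsystem of rank $r$ whose factors all have type $A$. To see this, use $D_n\supset A_1^2\times D_{n-2}$, $E_6\supset A_2^3$, $E_7\supset A_7$ and $E_8\supset A_8$.

In each factor $\mathfrak{sl}_n$, consider the matrices whose only entries are $x_i$ at $(i+1,i)$, for $i<n$, and $z_j$ at $(1,j)$, for $j\geq2$. Let $-S$ be the set of the corresponding roots, over all factors. The characteristic polynomial of such a matrix is
\[
t^n-\sum_{j=2}^nz_jx_1\cdots x_{j-1}t^{n-j}.
\]
Every characteristic polynomial occurs. So $\mathfrak D(\sum\xi_\beta e_{-\beta})$ is a nonzero polynomial in the $\xi_\beta$. Its nonzero coefficients are units for $p>p_0$.

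Let $v_j$ be the valuation of $z_jx_1\cdots x_{j-1}$. It is a linear form in the $c_\beta$. In each factor we require $v_n\equiv1\bmod n$, and $v_j>jv_n/n$ for $j<n$. We also require that the monomials of $\mathfrak D$ have distinct valuations. These conditions can be met by positive integers $c_\beta$: they ask for a point of a congruence class, in a nonempty open cone, outside finitely many hyperplanes.

Take $\xi_\beta\in\bar k[[\pi]]$ with these valuations. Then $d=\val\mathfrak D(\xi)$ is finite and depends only on $\Phi$. Each characteristic polynomial is irreducible over $\bar k((\pi))$, by its Newton polygon. So the centralizer of $\xi$ is an anisotropic maximal torus. Choose $c$ larger than $2d$ and than all the $c_\beta$. By Lemma \ref{hensel}(2), any element of $\kg(\bar k[[\pi]])$ with the same invariants modulo $\pi^c$ also has anisotropic centralizer. It cannot lie in a proper parabolic subalgebra. This proves (1).

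Since $G$ is adjoint, there is a cocharacter $y_\beta^0$ with $\langle\beta,y_\beta^0\rangle=1$. Write $c+c'-c_\beta=2s+\epsilon$ with $\epsilon\in\{0,1\}$, and put $y_\beta=s\beta^\vee+\epsilon y_\beta^0$. As $\beta$ is long, $\langle\alpha,\beta^\vee\rangle\leq1$ for $\alpha\neq\beta$. So $\langle\alpha,y_\beta\rangle\leq(c+c')/2+C$, and (2) holds for $c'$ large.
\end{proof}

\subsection{Averaging over split places}

Let $\widetilde F/F$ be the splitting field of $T$, and $\Lambda=X_*(T)$. The extension is tame and unramified outside $\Delta$, so $\widetilde F$ has genus at most $CN$. Write $\widetilde\Gamma\subset W$ for its Galois group, $\mathcal C$ for its idele class group, and $\mathcal C^0$ for the classes of degree zero. Let $\cN\subset[T]$ be the image of $\Lambda\otimes\mathcal C^0$ under the norm.

The group $\ker^1(F,T)$ is a quotient of $\widehat H^0(\widetilde\Gamma,\Lambda\otimes\mathcal C)$. By Tate--Nakayama, the latter is $\widehat H^{-2}(\widetilde\Gamma,\Lambda)$. So $|\ker^1(F,T)|\leq C$, and as measures on $\Pi$,
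\begin{equation}\label{dominate}
\mu_{T,g}\leq C\nu .
\end{equation}

Let $f$ be a real function on $[G]/K(D_0)$, with $\deg D_0\leq N$ and $\|f\|_\infty\leq1$. Let $\bar f$ be the function on $\Pi$ obtained by averaging $f$ over $\cN$.

Let $n$ be a multiple of $|W|$ with $\eta_1N\leq n\leq2\eta_1N$, for a small $\eta_1>0$ to be chosen. Consider the places of $\widetilde F$ of degree $n$ over $k$ that lie above completely split places outside $D_0+\Delta$. There are at least $q^n/2n$ of them. Fix two, $\tilde v$ and $w_0$, above different places of $F$. Let $v$ be the place below $\tilde v$, and let $\Sigma$ be the set of those not above $v$. For $y\in\Lambda$ and $w\in\Sigma\cup\{\tilde v\}$, put
\[
t(y,w)=\Nm\bigl(y\otimes\pi_w\pi_{w_0}^{-1}\bigr)\in T(\A).
\]
Its class lies in $\cN$. Let $y_1,\dots,y_r$ be a basis of $\Lambda$. We form the random element $s=\prod_it(y_i,w_i)$, with the $w_i$ independent and uniform in $\Sigma$. For $z\in\Pi$, put $Af(z)=\mathbb E\,f(zs)$.

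\begin{lem}\label{weil}
We have $\|Af-\bar f\|_{L^2(\nu)}\leq C^Nq^{-n/2}$.
\end{lem}
\begin{proof}
Let $\mathrm{Cl}^0$ be the degree zero ray class group of $\widetilde F$ whose modulus is the pullback of $D_0+C\Delta$. This modulus has degree at most $CN$. By Lemma \ref{hensel}(3), the group $\Lambda\otimes\mathcal C^0$ acts on $f$ through the finite group $\Lambda\otimes\mathrm{Cl}^0$.

Let $\omega$ be a nontrivial character of $\mathrm{Cl}^0$, extended to a ray class character of finite order. Its $L$-function is a polynomial of degree at most $CN$. By Weil's theorem, the sum of $\omega(\pi_w)$ over the places of degree $n$ prime to the modulus is at most $CNq^{n/2}$ in absolute value. All but $CN+O_X(q^{n/2})$ of these places lie in $\Sigma$. So $A$ acts on each nontrivial eigenspace of $\Lambda\otimes\mathrm{Cl}^0$ by a scalar of absolute value at most $C^Nq^{-n/2}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}\label{end}

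We subtract $f^\flat$ and take real and imaginary parts. So we may assume that $f$ is as above, with $f^\flat=0$ and $\deg D_0\leq n$.

At a split place outside $\Delta$, the torus $g^{-1}Tg$ is conjugate to $T_0$ by an integral element. Multiplying $g_v$ by an element of $G(\co_v)$ does not change $\mu_{T,g}(f)$. So we assume $g_v^{-1}Tg_v=T_0$, and we use $\tilde v$ to identify $\Lambda$ with $X_*(T_0)$.

Take the data of Lemma \ref{config}. If $|S|$ is odd, add to $S$ an index $*$ with $y_*=0$. Call the resulting index set $S^+$; its cardinality $j$ is even. Put $t_\beta=t(y_\beta,\tilde v)$. The function $\bar f$ is invariant under the $t_\beta$, so Lemma \ref{weil} gives
\begin{equation}\label{factor}
\nu(\bar f^{\,j})\leq\Bigl|\int_\Pi\prod_{\beta\in S^+}Af(zt_\beta)\,d\nu(z)\Bigr|+C^Nq^{-n/2}
\leq\max_{(s_\beta)}\Bigl|\nu\Bigl(\prod_{\beta\in S^+}f_\beta\Bigr)\Bigr|+C^Nq^{-n/2}.
\end{equation}
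Here each $s_\beta$ runs over the possible values of $s$, and $f_\beta(x)=f(xg^{-1}s_\beta t_\beta g)$ is a function on $[G]$.

Fix $(s_\beta)$. The element $g^{-1}s_\beta t_\beta g$ has component $y_\beta(\pi)$ at $v$. It has at most $C$ other nontrivial components. They sit at places of degree $n$ and have bounded Cartan invariants. So all the $f_\beta$ have a common level $D$, with $\deg D\leq Cn$ and with multiplicity $c+c'$ at $v$. For $\eta_1$ small, $\deg D\leq\eta N$.

Let $\beta\in S$. The function $f_\beta$ is invariant under $y_\beta(\pi)G(\co_v)y_\beta(\pi)^{-1}$. This group contains $T_0(\co_v)$ and the root subgroups $U_\alpha(\pi^{\langle\alpha,y_\beta\rangle}\co_v)$. By Lemma \ref{config}(2), the characters of $V(k)$ that occur in $f_\beta$ have the form $\xi_\beta e_{-\beta}$ with $\val\xi_\beta\geq c_\beta$. Write
\[
f_\beta=f_\beta'+f_\beta'',
\]
where $f_\beta'$ collects the characters with $\val\xi_\beta=c_\beta$. Then $f_\beta''$ is the average of $f_\beta$ over $U_\beta(\pi^{\langle\beta,y_\beta\rangle-1}\co_v)$. If the index $*$ is present, then $f_*$ is $V(k)$-invariant, and we put $f'_*=f_*$.

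By Lemma \ref{config}(1), the product of the $f_\beta'$ is a sum of at most $|V(k)|\leq q^{Cn}$ eigenfunctions with elliptic characters, each bounded by $1$. Proposition \ref{cancel} gives
\begin{equation}\label{principal}
\Bigl|\nu\Bigl(\prod_{\beta\in S^+}f_\beta'\Bigr)\Bigr|\leq C^Nq^{-\eta N/2+Cn}.
\end{equation}
The difference $\prod f_\beta-\prod f_\beta'$ is bounded pointwise by $2^j\sum_{\beta\in S}|f_\beta''|$.

The function $f''_\beta$ is a translate of the average of $f$ over $U_\beta(\pi^{-1}\co_v)$. Since $f^\flat=0$, strong approximation \cite{Pr} shows that the representation of $G(F_v)$ generated by $f$ in $L^2([G])$ has no nonzero vector fixed by $\Gsc(F_v)$. We apply Oh's bound \cite[Thm. 1.1]{Oh}, which holds as $r\geq2$, with the strongly orthogonal system consisting of the highest root. In such a representation, it bounds the matrix coefficient of a $G(\co_v)$-fixed unit vector on $G(\co_v)\beta^\vee(\pi)G(\co_v)$ by $Cq^{-n}$. This double coset contains $U_\beta(\pi^{-1}\co_v)\setminus U_\beta(\co_v)$, and $U_\beta(\co_v)$ has index $q^n$ in $U_\beta(\pi^{-1}\co_v)$. Hence
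\[
\|f_\beta''\|_{L^2([G])}\leq Cq^{-n/2}.
\]
By Proposition \ref{upper},
\begin{equation}\label{error}
\nu(|f_\beta''|)\leq C^N\bigl(q^{-n/2}+q^{-\eta N+Cn}\bigr).
\end{equation}

Choose $\eta_1$ so small that $-\eta N/2+Cn\leq-n/2$ in \eqref{principal} and \eqref{error}. It depends only on $\Phi$ and $\theta$. Since $j$ is even, Jensen's inequality and \eqref{dominate}--\eqref{error} give
\[
|\mu_{T,g}(f)|^j=|\mu_{T,g}(\bar f)|^j\leq C\,\nu(\bar f^{\,j})\leq C^Nq^{-\eta_1N/2}.
\]
For $q>q_0=C^{4/\eta_1}$, the right side is at most $q^{-\eta_1N/4}$. Theorem \ref{main} follows with $\delta=\eta_1/5j$.\qed

\subsection{Proof of Theorem \ref{kernel}}

Let $\gamma'$ be counted by $R(g)$, and let $T'$ be its centralizer. The tori $T$ and $T'$ have the same monodromy. Put $\cQ=\ad E_g/\kt_g$, where $\kt_g$ is now attached to $T'$. Through the Killing form, $\Ad\gamma'-1$ defines an injection $\cQ\to\cQ^\vee(D_\lambda)$, for an effective divisor $D_\lambda$ of degree at most $|\lambda|$. Together with the last assertion of Lemma \ref{degree}, whose proof uses only that $T'$ is anisotropic over $\bar kF$, this gives
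\[
\theta|\lambda|\leq2N(T',g)\leq|\Phi|\,|\lambda| .
\]
So Theorem \ref{main} applies to every such pair $(T',g)$, with $2\theta/|\Phi|$ in place of $\theta$. The error is at most $q^{-\delta_1|\lambda|}$, for some $\delta_1>0$. By Lemma \ref{reduction}, $R$ has finite support in $[G]/G(\OO)$.

We unfold $R$ by $G(F)$-classes of $\gamma'$, and then by $T'(\A)$-orbits of cosets $gG(\OO)$. This writes the measure $R(x)dx$ on $[G]/G(\OO)$ as a combination of the $\mu_{T',g}$ with positive coefficients.

Let $f$ be the characteristic function of the point $x$, let $\Omega$ be its spinor genus, and let $\mu$ be one of these packets. The image of $\mu$ in the group of spinor genera is uniform on a coset of a subgroup. So either $\mu(\Omega)=0$, and then $\mu(f)=\mu(f^\flat)=0$, or $\mu(\Omega)\geq\vol\Omega$, and then $\mu(f^\flat)\geq\vol(x)$. In both cases
\[
|\mu(f)-\mu(f^\flat)|\leq q^{-\delta_1|\lambda|}\vol(x)^{-1}\mu(f^\flat).
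\]
We sum over the packets, using $\int Rf=\vol(x)R(x)$ and $\int Rf^\flat=\vol(x)R^\flat(x)$. By \eqref{volume}, this gives the estimate with $\delta=\delta_1/3$.

Finally, rational points of all the affine Springer fibers provide $h\in G^+$ with $R(h)>0$. Then $R^\flat(1)>0$, and so $R(1)>0$.\qed

\end{document}
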